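# Learning smoothed mixtures of many general Gaussians in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time algorithm that learns a smoothed mixture of $k$ Gaussians in $\mathbb R^n$ with unknown, unequal, general covariances. For each fixed $\gamma>0$, it works for all $k\le\exp(n^{1-\gamma})$. It suffices to perturb either the means or the covariances by an inverse polynomial amount. The best previous guarantee, due to Ge, Huang and Kakade, required $k=O(\sqrt n)$. We also show that polynomially many samples do not suffice in general when $\log k=n^{1-o(1)}$. Like Usevich's lifting approach to ParaTuck-2 decomposition, the algorithm uses the left kernel of a lifted data matrix to reduce the problem to an ordinary tensor decomposition.

## 1. Introduction

We are given independent samples from $\sum_{i=1}^k w_i\,\mathcal N(\mu_i,\Sigma_i)$ on $\mathbb R^n$ and must estimate all the parameters. For fixed $k$ this takes polynomial time [3, 12], but in the worst case the number of samples must be exponential in $k$ [12]. Smoothed analysis asks whether a small random perturbation of the parameters removes this obstruction.

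### Previous results

For restricted covariances, any polynomial number of components can be handled. Bhaskara, Charikar, Moitra and Vijayaraghavan [4] proved this for diagonal covariances and perturbed means. Anderson, Belkin, Goyal, Rademacher and Voss [1] proved it for a common known covariance.

For general covariances, Ge, Huang and Kakade [8] gave a smoothed polynomial-time algorithm for $k=O(\sqrt n)$. To our knowledge, this remains the best unconditional result. They conjectured that $k$ close to $n$ is attainable (see [2, §1]), and Garg, Kayal and Saha [7, §1.3] raised the goal of any $k=\mathrm{poly}(n)$. Progress toward this goal has concerned zero-mean mixtures, whose moments are sums of powers of quadratic forms.

- Garg, Kayal and Saha [7] recover polynomially many generic components from *exact* moments.
- Bafna, Hsieh, Kothari and Xu [2] tolerate inverse polynomial error for fully random quadratic forms. For smoothed forms they tolerate only exponentially small error, and they note that this does not give efficient learning from samples.
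- Chandra, Garg, Kayal, Mittal and Sinha [6] give a noise-tolerant algorithm whose smoothed guarantee depends on conjectured singular value bounds.
- A smoothed guarantee for sums of cubes of quadratics was claimed in an earlier version of [5] and withdrawn in the corrected version.

### The model

Fix $d\in\{1,2\}$ and $\rho=n^{-\kappa}$, where $\kappa\ge0$.

1. An adversary chooses all mean coordinates and off-diagonal covariance entries in $[-n,n]$.
2. If $d=1$, independent $\mathcal N(0,\rho^2)$ noise is added to every mean coordinate. If $d=2$, it is instead added to every off-diagonal covariance entry, preserving symmetry.
3. After seeing the result, the adversary chooses weights $w_i\ge\omega$ summing to one, and diagonal entries in $[0,n^3]$ that make every $\Sigma_i$ positive semidefinite.

Other polynomial bounds on the parameters reduce to these by rescaling. Perturbing both means and covariances, as in [8], is covered by conditioning on one of the two perturbations.

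### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $\gamma\in(0,1)$, $n\ge n_0(\gamma)$ and $2\le k\le\exp(n^{1-\gamma})$. With probability at least $1-\exp(-n^{\gamma/9})$ over the perturbation, the following holds for every choice in step 3 and all $\varepsilon,\delta\in(0,1)$.

Given $k,\gamma,\rho,\omega,\varepsilon,\delta$ and
$$N=(nk)^{C(1+\kappa)/\gamma}\,\omega^{-C}\,\varepsilon^{-2}\log(2/\delta)$$
samples, the algorithm of Section 7 runs in time $\mathrm{poly}(N)$. With probability at least $1-\delta$, it returns every weight, mean coordinate and covariance entry to within $\varepsilon$, up to relabelling the components.

This settles the case $k=\mathrm{poly}(n)$, with an exponent that does not depend on $k$. For $d=1$, the covariances are worst-case and may be singular. For $d=2$, the means are worst-case and may all be zero. Time counts real arithmetic operations, with spectral decompositions computed to inverse polynomial accuracy. We have not optimized the constants, which are large.

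The range of $k$ is essentially the largest possible.

**Theorem 2.** Fix $d\in\{1,2\}$ and $\kappa\ge3$. Suppose $\ln k=n^{1-o(1)}$ and $\ln k\le n$. For any estimator that uses $k^{O(1)}$ samples, there is an instance of the model on which it achieves accuracy $\varepsilon=k^{-3}$ with probability $o(1)$. The weights of this instance are at least $1/(2k)$ and are fixed before the perturbation.

### Method and credit

Usevich [14] computes ParaTuck-2 decompositions in three steps. He lifts the data by tensor powers. He shows that, under a full-rank assumption, the left kernel of the lifted matrix contains only relations forced by the hidden structure. A second nullspace computation then produces a tensor with an ordinary CP decomposition.

Our algorithm has a similar outline. Our lifted matrix pairs monomials in a small set $Y$ of coordinates with monomials in the remaining coordinates. A polynomial in its left kernel has mean zero under *each component separately*. Our second nullspace consists of the polynomials whose low-order derivatives lie in that kernel. In low-degree moments, such a polynomial behaves like a constant on each component. Reweighting the samples by two such polynomials gives a tensor of rank $k$, which we decompose by simultaneous diagonalization [10, 11].

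The unequal split of the coordinates is related to the projected partial derivatives of [2, 7]. The main difficulty is quantitative stability. We obtain it from a shift lemma, which converts explicit well-conditioned configurations into smoothed lower bounds. One configuration uses an error-correcting code, in the spirit of the combinatorial designs used for exact nondegeneracy in [7]. Theorem 2 is a moment-matching argument; compare the lower bounds in [1, 13].

## 2. Setup

**Parameters.** Put $H=nk$ and $m=\lfloor n^{\gamma/9}\rfloor$. Let $s$ be the least even integer with $m^s\ge H$, and put $\Lambda=(n/\rho)^s$. For $n\ge n_0(\gamma)$,
$$m\ge4000,\qquad 2\le s\le n^{1-\gamma},\qquad sm^9\le n,\qquad H\le\Lambda\le H^{O((1+\kappa)/\gamma)}.$$
All constants implicit in $O(\cdot)$ in Sections 2–7 are absolute.

Choose pairwise disjoint sets of coordinates as follows:

- $m$ *inner blocks*, each of size $576sm$;
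- $m$ *outer blocks*, each of size $sm^7$.

Let $Y$ be the union of the inner blocks, and let $\ell=|Y|=576sm^2$.

Write $\theta_{i,\{a\}}=\mu_{i,a}$, and $\theta_{i,\{a,b\}}=\Sigma_{i,ab}$ for $a\ne b$. The perturbed parameters are the $\theta_{i,S}$ with $|S|=d$. For each $i$, Gaussian tails give
$$\Pr\big[\max_S|\theta_{i,S}|>2n\big]\le n^2e^{-n^2/2}\le H^{-2}.\tag{1}$$

**Generating functions.** Let $\mathbb E$ denote expectation under the mixture, and $\mathbb E_i$ expectation under component $i$. Put
$$G_i(z)=\exp\big(\mu_i^{\mathsf T}z+\tfrac12z^{\mathsf T}\Sigma_i z\big),\qquad G_i^\circ(z)=\exp\Big(\sum_S\theta_{i,S}z^S\Big),$$
where $z^S=\prod_{a\in S}z_a$. Thus $G_i=G_i^\circ\exp(\frac12\sum_a\Sigma_{i,aa}z_a^2)$, and $G_i^\circ$ does not depend on step 3 of the model.

For a polynomial $P$ and a power series $G$, define $\langle P,G\rangle=(P(\partial)G)(0)$. Then
$$\mathbb E_i[\partial^\beta P]=\langle P,z^\beta G_i\rangle.\tag{2}$$

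We use the following form of Wick's formula (see [9]).

**Lemma 3.** For all polynomials $P,R$,
$$\mathbb E_i[PR]=\sum_\beta\frac1{\beta!}\,\mathbb E_i[\partial^\beta P]\;\mathbb E_i[(\Sigma_i\nabla)^\beta R].$$

*Proof.* We have
$$G_i(z+z')=G_i(z)G_i(z')e^{z^{\mathsf T}\Sigma_i z'}=\sum_\beta\frac1{\beta!}\,z^\beta G_i(z)\,(\Sigma_i z')^\beta G_i(z').$$
Apply $P(\partial_z)R(\partial_{z'})$ and set $z=z'=0$. ∎

**Norms.** Polynomials carry the Euclidean norm of their coefficients, and linear maps carry the operator norm. We write $[f]_r$ for the truncation of $f$ to degree at most $r$. We use the following facts in degrees $O(s)$.

- The number of monomials and all factorials $\beta!$ are at most $\Lambda^{O(1)}$. Hence the $\ell^1$, $\ell^2$ and $\ell^\infty$ norms agree up to a factor $\Lambda^{O(1)}$.
- The $\ell^1$ norm is submultiplicative. Suppose $q(0)=0$ and $\|q\|_1\le n^{O(1)}$. Then truncated multiplication by $e^{q}$ or $e^{-q}$ has norm at most $\Lambda^{O(1)}$.
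- A linear substitution of variables with coefficients in $[-1,1]$ has norm at most $\Lambda^{O(1)}$.

In particular, if all $|\theta_{i,S}|\le2n$, then all component moments of order $O(s)$ are at most $\Lambda^{O(1)}$ in absolute value.

## 3. The shift lemma

If many small shifts of a linear map have robustly independent ranges, then only a few of those ranges can come close to a fixed low-dimensional subspace. A small shift changes a Gaussian distribution only mildly, so the unshifted range is also unlikely to come close.

**Lemma 4.** Let $\xi\sim\mathcal N(\bar\xi,\rho^2I)$. Let $B(\xi)$ be a linear map between fixed Euclidean spaces, depending continuously on $\xi$. Let $\Delta_1,\dots,\Delta_M$ be fixed vectors of norm at most $\rho$. Suppose that, with probability at least $1-\eta$,
$$\Big\|\sum_{c=1}^M B(\xi+\Delta_c)p_c\Big\|\ge\sigma\max_c\|p_c\|\qquad\text{for all }p_1,\dots,p_M.\tag{3}$$
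Let $\mathcal V$ be a fixed subspace of dimension at most $D$. Then, except with probability at most $\sqrt{e(\eta+D/M)}$,
$$\operatorname{dist}(B(\xi)p,\mathcal V)\ge\frac{\sigma}{D+1}\|p\|\qquad\text{for all }p.\tag{4}$$

*Proof.* Call a parameter vector *bad* if (4) fails there. We claim that when (3) holds, at most $D$ of the vectors $\xi+\Delta_c$ are bad.

Otherwise, there are $D+1$ indices $c$ and unit vectors $p_c$ such that each $v_c=B(\xi+\Delta_c)p_c$ has distance less than $\sigma/(D+1)$ from $\mathcal V$. The projections of these $v_c$ onto $\mathcal V$ are linearly dependent. So some combination $\sum\lambda_cv_c$ with $\max|\lambda_c|=1$ is orthogonal to $\mathcal V$. Its norm is less than $\sigma$, contradicting (3).

By averaging, some $c$ satisfies $\Pr[\xi+\Delta_c\text{ is bad}]\le\eta+D/M$. Under the law of $\xi+\Delta_c$, the likelihood ratio of $\xi$ to $\xi+\Delta_c$ has second moment $\exp(\|\Delta_c\|^2/\rho^2)\le e$. Cauchy–Schwarz finishes the proof. ∎

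In both applications, $\eta\le H^{-2}$ and $D/M\le H^{-2}$, so the failure probability is at most $3/H$. Each shift adds
$$\tau=\rho/n$$
to at most $n$ parameters, and therefore has norm at most $\rho$. We verify (3) by recovering each $p_c$ from the sum with a linear map of norm at most $\Lambda^{O(1)}$.

## 4. Selecting a component from outside $Y$

The next proposition plays the role of the full-rank assumption in [14].

**Proposition 5.** Fix $i$. Outside an event of probability at most $(3/H)^m$, and provided all $|\theta_{j,S}|\le2n$, the following holds for every choice of diagonals. There is a polynomial $P_i$ in the variables outside $Y$, with degree at most $s$ and norm at most $\Lambda^{O(1)}$, such that
$$\mathbb E_j[RP_i]=\mathbf 1_{i=j}\,\mathbb E_j[R]\tag{5}$$
for every $j$ and every polynomial $R$ in the variables $Y$.

*Proof.* Fix an outer block $J$, with variables $x$. Let $A_j$ be the $Y\times J$ submatrix of $\Sigma_j$. Let $h_j$ and $h_j^\circ$ be $G_j$ and $G_j^\circ$ with all variables outside $J$ set to zero. By (2) and Lemma 3, it suffices to find $P_i(x)$ satisfying
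$$\langle P_i,(A_jx)^\beta h_j\rangle=\mathbf 1_{i=j}\mathbf 1_{\beta=0}\qquad\text{for all }j,\beta.\tag{6}$$

Let $\xi=(\theta_{i,S})_{S\subseteq J,\,|S|=d}$, and condition on all other perturbed parameters. This fixes every $A_j$, and it fixes $h_j^\circ$ for $j\ne i$.

*Step 1: restrict to $\ker A_i$.* We can split $x=(x',x'')$, with at most $\ell$ variables in $x''$, so that
$$\ker A_i=\{x''=Lx'\},\qquad |L_{ab}|\le1.$$
To do so, choose a row basis of $A_i$, let $x''$ index its maximal minor of largest absolute value, and apply Cramer's rule. If $A_i=0$, take $x''$ empty.

Let $\mathcal A$ be $\mathbb R[x']$ modulo all squares of variables and all monomials of degree greater than $s$. The substitution $x''=Lx'$ defines a ring homomorphism $\pi:\mathbb R[[x]]\to\mathcal A$ with $\pi(A_ix)=0$. Define
$$\mathcal V=\operatorname{span}\big\{\pi\big((x'')^\alpha(A_jx)^\beta h_j^\circ\big):j\ne i,\ \text{all }\alpha,\beta\big\}.$$
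This subspace is fixed by the conditioning. The generators with $|\alpha|+|\beta|>s$ vanish, so
$$\dim\mathcal V\le k\binom{2\ell+s}{s}\le m^s\big(e(1152m^2+1)\big)^s\le m^{4s}.$$

*Step 2: show that $\pi(h_i^\circ)$ is far from $\mathcal V$.* For each set $I$ of $s$ variables from $x'$, fix a partition of $I$ into sets $S$ of size $d$. Let $\Delta_I$ add $\tau$ to the corresponding parameters $\theta_{i,S}$. The number of shifts is at least
$$\binom{sm^7-\ell}{s}\ge m^{6s}.$$

The shift $\Delta_I$ multiplies $\pi(h_i^\circ)$ by $\chi_I=\prod_S(1+\tau x^S)$. The degree-$s$ part of $\chi_I$ is $\tau^{s/d}x^I$. Thus we can recover $\lambda_I$ from
$$\sum_I\lambda_I\,\pi(h_i^\circ)\chi_I$$
by multiplying by $\pi(h_i^\circ)^{-1}$, reading the coefficient of $x^I$, and dividing by $\tau^{s/d}$. When $\|\xi\|_\infty\le2n$, this map has norm at most $\Lambda^{O(1)}$.

Apply Lemma 4 with $B(\xi)\lambda=\lambda\pi(h_i^\circ)$, using (1). Except with probability $3/H$,
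$$\operatorname{dist}(\pi(h_i^\circ),\mathcal V)\ge\Lambda^{-O(1)}.\tag{7}$$

Now remove the conditioning. The event (7) depends only on parameters $\theta_{j,S}$ with $S\subseteq Y\cup J$ and $S\cap J\ne\emptyset$. These events are therefore independent across the $m$ outer blocks. Except with probability $(3/H)^m$, some block satisfies (7). Fix such a block.

*Step 3: restore the diagonals.* For any choice of diagonals, $\pi(h_j)=\psi_j\pi(h_j^\circ)$, where
$$\psi_j=\exp\Big(\tfrac12\sum_{x_a\text{ in }x''}\Sigma_{j,aa}\,\pi(x_a)^2\Big).$$
Both $\psi_j$ and $\psi_j^{-1}$ are polynomials in $\pi(x'')$. Multiplication by either one therefore preserves $\mathcal V$, and it has norm at most $\Lambda^{O(1)}$. Consequently,
$$\pi((A_jx)^\beta h_j)\in\mathcal V\quad(j\ne i),\qquad \operatorname{dist}(\pi(h_i),\mathcal V)\ge\Lambda^{-O(1)}.$$

Choose a functional $\varphi$ of norm at most $\Lambda^{O(1)}$ that vanishes on $\mathcal V$ and equals one at $\pi(h_i)$. The functional $\varphi\circ\pi$ depends only on coefficients of degree at most $s$. It therefore equals $\langle P_i,\cdot\rangle$ for a polynomial $P_i$ of the required degree and norm. This gives (6) for $j\ne i$ and for $(j,\beta)=(i,0)$. The remaining cases follow from $\pi(A_ix)=0$. ∎

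## 5. Polynomials in $Y$ that imitate indicators

**Proposition 6.** Fix $i$ and $r\in\{2s,36s\}$. Except with probability $(3/H)^m$, there is a polynomial $Q_i$ in the variables $Y$, with degree at most $17r$ and norm at most $\Lambda^{O(1)}$, such that
$$\mathbb E_j[Q_i]=\mathbf 1_{i=j},\qquad \mathbb E_j[\partial^\beta Q_i]=0\quad(1\le|\beta|\le r)\tag{8}$$
for every $j$ and every choice of diagonals.

*Proof.* Fix an inner block, with variables $y$. Work in $\mathbb R[y]$ modulo the squares of the variables. Let $g_j$ be the image of $G_j$ after setting all other variables to zero. It does not depend on the diagonal of $\Sigma_j$.

Let $\xi$ consist of the perturbed parameters of component $i$ inside this block, and condition on all others. Define
$$B(\xi)p=[pg_i]_{17r}\quad(\deg p\le r),\qquad \mathcal V=\operatorname{span}\{[y^\beta g_j]_{17r}:j\ne i,\ |\beta|\le r\}.$$
Then $\dim\mathcal V\le k(576e\,sm/r)^r\le m^{3r}$.

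*Step 1: choose the shifts.* Put $t=8r$. Choose disjoint $d$-element subsets $S(u,v)$ of the block, for $u\in[t]$ and $v\in[m]$. They fit because $dtm\le576sm$.

Greedily choose a code $\mathcal C\subseteq[m]^t$ whose words have pairwise Hamming distance greater than $2r$. A ball of radius $2r$ has at most $2^tm^{2r}$ points, so
$$|\mathcal C|\ge(m^6/256)^r\ge m^{5r}.$$
For $c\in\mathcal C$, let $\Delta_c$ add $\tau$ to $\theta_{i,S(u,c_u)}$ for every $u$. This multiplies $g_i$ by
$$\chi_c=\prod_{u=1}^t\big(1+\tau y^{S(u,c_u)}\big).$$

*Step 2: isolate one codeword.* Fix $c$ and write $S_u=S(u,c_u)$. For a polynomial $f$, let $f_u$ be the coefficient of $y^{S_u}$, regarded as a polynomial in the variables outside $S_u$. Define
$$O_uf=\tau^{-1}(1+\tau y^{S_u})f_u.$$
The operators $O_u$ commute, since they act on disjoint sets of variables. If $f$ involves no variable of $S_u$, then
$$O_uf=0,\qquad(1-O_u)\big((1+\tau y^{S_u})f\big)=0.\tag{9}$$
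Set
$$\mathcal O_c=\sum_{\substack{I\subseteq[t]\\|I|\ge t-r}}\ \prod_{u\in I}O_u\prod_{u\notin I}(1-O_u).$$
We claim that, for $|\beta|\le r$ and $c'\in\mathcal C$,
$$\mathcal O_c(y^\beta\chi_{c'})=\mathbf 1_{c=c'}\,y^\beta\chi_c.\tag{10}$$

Suppose first that $c'=c$. The sum over *all* $I\subseteq[t]$ is the identity operator. Each omitted $I$ has more than $r$ indices outside it, while $y^\beta$ meets at most $r$ of the sets $S_u$. By the second identity in (9), every omitted term kills $y^\beta\chi_c$.

Now suppose that $c'\ne c$. The two words agree in fewer than $t-2r$ positions. Hence $y^\beta\chi_{c'}$ involves variables from fewer than $t-r$ of the sets $S_u$. By the first identity in (9), every retained term kills it. This proves (10).

*Step 3: verify (3).* Let $f=\sum_cp_c\chi_c$, where $\deg p_c\le r$. Then
$$\sum_cB(\xi+\Delta_c)p_c=[g_if]_{17r}.$$
Truncated multiplication by $g_i^{-1}$ recovers $[f]_{17r}$. Each $O_u$ lowers degrees by at most two, and $r+2t=17r$. So $[f]_{17r}$ determines $[\mathcal O_cf]_r$. By (10),
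$$p_c=[\chi_c^{-1}\mathcal O_cf]_r.$$
In the $\ell^1$ operator norm, $\|O_u\|\le2/\tau$ and $\|\mathcal O_c\|\le(1+4/\tau)^t\le\Lambda^{O(1)}$. Thus the whole recovery map has norm at most $\Lambda^{O(1)}$ when $\|\xi\|_\infty\le2n$.

*Step 4: conclude.* By Lemma 4, except with probability $3/H$,
$$\operatorname{dist}([pg_i]_{17r},\mathcal V)\ge\Lambda^{-O(1)}\|p\|\qquad(\deg p\le r).$$
With the conditioning removed, these events are independent across the inner blocks. So some block satisfies this bound, except with probability $(3/H)^m$.

In that block, apply the bound to all $p$ with constant term one. It shows that $[g_i]_{17r}$ has distance at least $\Lambda^{-O(1)}$ from the span of the vectors $[y^\beta g_j]_{17r}$ with $|\beta|\le r$ and $(j,\beta)\ne(i,0)$. Choose a functional of norm at most $\Lambda^{O(1)}$ that vanishes on this span and equals one at $[g_i]_{17r}$. It has the form $\langle Q_i,\cdot\rangle$ for a multilinear polynomial $Q_i$ of degree at most $17r$. Equation (2) now gives (8). ∎

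**The good event.** We also need one monomial whose expectations distinguish the components. For $|S|=d$, the number $\mathbb E_j[X^S]$ is $\theta_{j,S}$ plus an unperturbed quantity. By the bound on a Gaussian density and a union bound, these $k$ numbers are pairwise at least
$$g=\rho H^{-3}$$
apart, except with probability at most $1/H$. Distinct sets $S$ give independent events, and there are at least $m$ such sets.

Call the perturbation *good* if:

- all $|\theta_{i,S}|\le2n$;
- Propositions 5 and 6 supply their polynomials for all $i$ and both values of $r$;
- some monomial of degree $d$ has $g$-separated component expectations.

For $n\ge n_0(\gamma)$, the probability that the perturbation is not good is at most
$$kn^2e^{-n^2/2}+3k(3/H)^m+H^{-m}\le\exp(-n^{\gamma/9}).$$
In Sections 6 and 7, fix a good perturbation and any admissible diagonals and weights. Put $\Gamma=\Lambda/\omega$.

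## 6. The lifted matrix and its kernel

Define
$$\Phi=\big(\mathbb E[X^{\alpha}X^{\alpha'}]\big)_{\alpha,\alpha'}.$$
Its rows are indexed by monomials in $Y$ of degree at most $612s$. Its columns are indexed by monomials outside $Y$ of degree at most $s$.

Identify polynomials with their coefficient vectors. For $r\in\{2s,36s\}$, define a linear map on polynomials $Q$ in $Y$ of degree at most $17r$ by
$$\Psi_rQ=\big(\Phi^{\mathsf T}\partial^\beta Q\big)_{1\le|\beta|\le r-s}.$$
Thus $\Psi_rQ=0$ says that these derivatives of $Q$ lie in the left kernel of $\Phi$.

**Lemma 7.**

(a) The polynomials of Proposition 6 for this $r$ satisfy $\Psi_rQ_i=0$.

(b) Let $Q$ be in the domain of $\Psi_r$, and let $R$ be any polynomial in all $n$ variables of degree at most $r-s$. Then, for every $j$,
$$\big|\mathbb E_j[QR]-\mathbb E_j[Q]\,\mathbb E_j[R]\big|\le\Gamma^{O(1)}\|\Psi_rQ\|\,\|R\|.$$

*Proof.* (a) Expand $\mathbb E_j[(\partial^\beta Q_i)X^{\alpha'}]$ by Lemma 3, with summation index $\beta'$. Only terms with $|\beta'|\le s$ can contribute. Each contains the factor $\mathbb E_j[\partial^{\beta+\beta'}Q_i]$, which vanishes by (8).

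(b) By (5),
$$w_j\,\mathbb E_j[\partial^\beta Q]=\mathbb E[(\partial^\beta Q)P_j]=(\partial^\beta Q)^{\mathsf T}\Phi P_j.$$
Hence $|\mathbb E_j[\partial^\beta Q]|\le\omega^{-1}\|P_j\|\,\|\Psi_rQ\|$ for $1\le|\beta|\le r-s$.

Now expand $\mathbb E_j[QR]$ by Lemma 3. The term $\beta=0$ is $\mathbb E_j[Q]\mathbb E_j[R]$, and the terms with $|\beta|>r-s$ vanish. There are at most $\Lambda^{O(1)}$ other terms. In each of them, $|\mathbb E_j[(\Sigma_j\nabla)^\beta R]|\le\Lambda^{O(1)}\|R\|$. ∎

## 7. The algorithm and the proof of Theorem 1

Set $\nu=\varepsilon\Gamma^{-C_1}$ and $\eta=\nu\Gamma^{-C_2}$, for sufficiently large absolute constants $C_1,C_2$. Hats denote quantities computed from estimated moments.

1. **Lift.** Estimate every moment of degree at most $647s$ to within $\eta$.

2. **Compute approximate kernels.** For $r=2s$ and $r=36s$, take the span of the eigenvectors of $\widehat\Psi_r^{\mathsf T}\widehat\Psi_r$ with eigenvalue at most $\nu^2$. Choose orthonormal bases $(f^{(1)}_b)$ and $(f^{(2)}_a)$ of these two spaces, respectively.

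3. **Form a tensor.** For every monomial $Z$ of degree at most two in all $n$ variables, including $Z=1$, form
$$(\widehat T_Z)_{ab}=\widehat{\mathbb E}\big[f^{(2)}_af^{(1)}_bZ\big].$$
Also form the vectors $\widehat v_q=(\widehat{\mathbb E}[f^{(q)}_a])_a$ for $q=1,2$.

4. **Diagonalize.** Let $U,V$ contain the top $k$ left and right singular vectors of $\widehat T_1$. Put
$$\widehat K=U^{\mathsf T}\widehat T_1V,\qquad\widehat N_Z=\widehat K^{-1}U^{\mathsf T}\widehat T_ZV.$$
Choose $Z_*$ to maximize the least distance between the $k$ eigenvalues of $\widehat N_{Z_*}$. Compute its spectral projectors $\widehat\Pi_1,\dots,\widehat\Pi_k$.

5. **Output**
$$\widehat\mu_{i,a}=\operatorname{tr}(\widehat\Pi_i\widehat N_{X_a}),\qquad\widehat\Sigma_{i,ab}=\operatorname{tr}(\widehat\Pi_i\widehat N_{X_aX_b})-\widehat\mu_{i,a}\widehat\mu_{i,b},$$
$$\widehat w_i=\widehat v_1^{\mathsf T}V\,\widehat\Pi_i\widehat K^{-1}U^{\mathsf T}\widehat v_2.$$

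**Cost.** There are at most $\Lambda^{O(1)}$ monomials in step 1, each with variance at most $\Lambda^{O(1)}$. The median-of-means estimator achieves the required accuracy with probability $1-\delta$, using $\Lambda^{O(1)}\eta^{-2}\log(2/\delta)$ samples. This is within the bound of Theorem 1. All matrices have at most $\Lambda^{O(1)}$ rows and columns.

Assume from now on that step 1 succeeds. The implicit constants below do not depend on $C_1$ or $C_2$.

**The approximate kernels see every component.** We have $\|\widehat\Psi_r-\Psi_r\|\le\Lambda^{O(1)}\eta\le\nu$. So each basis polynomial $f$ from step 2 satisfies
$$\|\Psi_rf\|\le2\nu.\tag{11}$$
By Lemma 7(a), the distance of $Q_i$ from the corresponding approximate kernel is at most
$$\|\widehat\Psi_rQ_i\|/\nu\le\Lambda^{O(1)}\eta/\nu.$$
No spectral gap is needed for this bound.

For $q=1,2$, let $M_q$ be the matrix with entries $(M_q)_{aj}=\mathbb E_j[f_a^{(q)}]$. Let the $i$-th row of $J_q$ contain the coordinates of the projection of $Q_i$ onto the approximate kernel. By (8), for large $C_2$,
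$$\|J_qM_q-I_k\|\le\Lambda^{O(1)}\eta/\nu\le\tfrac12.$$
Since $\|J_q\|\le\Lambda^{O(1)}$, it follows that
$$\sigma_k(M_q)\ge\Lambda^{-O(1)}.\tag{12}$$
The moment bounds also give $\|M_q\|\le\Lambda^{O(1)}$.

**The tensor is close to one of rank $k$.** Put $W=\operatorname{diag}(w_j)$, $D_Z=\operatorname{diag}(\mathbb E_j[Z])$ and
$$T_Z=M_2WD_ZM_1^{\mathsf T}.$$
Apply Lemma 7(b) with $r=36s$, $Q=f^{(2)}_a$ and $R=f^{(1)}_bZ$. This is allowed because $\deg R\le34s+2\le35s$. Then apply it with $r=2s$, $Q=f^{(1)}_b$ and $R=Z$. Together with (11) and the accuracy of step 1, this gives
$$\|\widehat T_Z-T_Z\|\le\Gamma^{O(1)}\nu.\tag{13}$$

**Reduction to an eigenproblem.** By (12), $\sigma_k(T_1)\ge\Gamma^{-O(1)}$. For large $C_1$, (13) then gives $\sigma_k(\widehat K)=\sigma_k(\widehat T_1)\ge\Gamma^{-O(1)}$. Put
$$F_1=V^{\mathsf T}M_1,\qquad F_2=U^{\mathsf T}M_2,\qquad K=U^{\mathsf T}T_1V=F_2WF_1^{\mathsf T}.$$
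By (13), $K$ is within $\Gamma^{O(1)}\nu$ of $\widehat K$, so $\|K^{-1}\|\le\Gamma^{O(1)}$. The square matrices $F_1,F_2$ are therefore invertible, with inverses of norm at most $\Gamma^{O(1)}$. Hence $\widehat N_Z$ is within $\Gamma^{O(1)}\nu$ of
$$N_Z=K^{-1}U^{\mathsf T}T_ZV=F_1^{-\mathsf T}D_ZF_1^{\mathsf T}.$$

**Stability of the projectors.** This diagonalization gives
$$\|(\zeta I-N_Z)^{-1}\|\le\frac{\Gamma^{O(1)}}{\operatorname{dist}(\zeta,\operatorname{spec}N_Z)}.\tag{14}$$
So every matrix on the segment from $N_Z$ to $\widehat N_Z$ has all its eigenvalues within $\nu'=\Gamma^{O(1)}\nu$ of $\operatorname{spec}N_Z$. Since $g\ge\Lambda^{-O(1)}$, we can take $C_1$ large enough that $\nu'\le g/20$.

For some $Z$, the eigenvalues of $N_Z$ are $g$-separated. By continuity along the segment, those of $\widehat N_Z$ are $(g-2\nu')$-separated. By the choice of $Z_*$, so are those of $\widehat N_{Z_*}$. These $k$ eigenvalues must therefore lie near $k$ distinct eigenvalues of $N_{Z_*}$, which are at least $g-4\nu'\ge g/2$ apart.

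Integrate the two resolvents around circles of radius $g/6$ centred at the eigenvalues of $N_{Z_*}$. The resolvent identity and (14) give, after relabelling,
$$\|\widehat\Pi_i-\Pi_i\|\le\Gamma^{O(1)}\nu,\qquad\Pi_i=F_1^{-\mathsf T}e_ie_i^{\mathsf T}F_1^{\mathsf T}.$$
Each circle has a real centre and encloses exactly one eigenvalue of the real matrix $\widehat N_{Z_*}$. Thus $\widehat\Pi_i$ is real.

**The output.** The exact quantities satisfy $\operatorname{tr}(\Pi_iN_Z)=\mathbb E_i[Z]$. Moreover, $\widehat v_q$ is within $\Lambda^{O(1)}\eta$ of $v_q=M_qw$, and
$$v_1^{\mathsf T}V\,\Pi_iK^{-1}U^{\mathsf T}v_2=w^{\mathsf T}e_ie_i^{\mathsf T}W^{-1}w=w_i.$$
All factors in these formulas have norm at most $\Gamma^{O(1)}$. Every output therefore has error at most $\Gamma^{O(1)}\nu$, which is at most $\varepsilon$ for large $C_1$. This proves Theorem 1. ∎

## 8. Proof of Theorem 2

Fix a constant $C>1$ such that the estimator uses at most $k^{C-1}$ samples. Start with all components equal to $\mathcal N(0,I)$. With probability $1-o(1)$, both of the following hold.

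- Every perturbation has absolute value at most $n\rho$. Keeping the diagonals equal to one, we then have $\|\mu_i\|\le1/n$ and $\|\Sigma_i-I\|_F\le1/n$.
- Any two components differ by more than $2\varepsilon$ in some parameter. Indeed, the failure probability for one fixed perturbed coordinate is $O(k^2\varepsilon/\rho)=o(1)$.

Condition on such components. On the exceptional event, choose the diagonals in any admissible way.

**An almost invisible change of weights.** Let $f_i$ be the density of component $i$ relative to $\mathcal N(0,I)$. It lies in $L^2(\mathcal N(0,I))$. Expand it in Hermite polynomials as $f_i=\sum_\alpha c_{i,\alpha}\mathrm{He}_\alpha$, where $\|\mathrm{He}_\alpha\|_{L^2}^2=\alpha!$. The Hermite generating function gives
$$\sum_\alpha c_{i,\alpha}z^\alpha=\exp\big(\mu_i^{\mathsf T}z+\tfrac12z^{\mathsf T}(\Sigma_i-I)z\big).$$

For a homogeneous polynomial of degree $p$, the quantity $\sum\alpha!\,c_\alpha^2$ equals $p!$ times the squared norm of its symmetric coefficient tensor. Symmetrization does not increase tensor norms. Only degrees divisible by $d$ occur in $f_i$, and its degree-$dj$ part has squared $L^2$ norm at most
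$$\frac{\|\mu_i\|^{2j}}{j!}\quad(d=1),\qquad\frac{(2j)!}{4^j(j!)^2}\|\Sigma_i-I\|_F^{2j}\quad(d=2).$$
Both bounds are at most $n^{-2j}$.

Put $L=\lceil C\ln k/\ln n\rceil$. Since $\ln k=n^{1-o(1)}$,
$$\ln\binom{n+2L}{2L}\le2L\ln\big(e(1+n/(2L))\big)=o(\ln k).$$
For large $n$, there are thus fewer than $k$ Hermite coefficients of degree at most $2L$. Choose a unit vector $v\in\mathbb R^k$, depending only on the components, such that all these coefficients of $\sum_iv_if_i$ vanish. In particular, $\sum_iv_i=0$. Also,
$$\Big\|\sum_iv_if_i\Big\|_{L^1}\le\sqrt k\sum_{j>L}n^{-j}\le k^{1/2-C}.\tag{15}$$

**A prior on the weights.** Independently of the components, let $\zeta$ be a standard Gaussian vector in the hyperplane $\sum_i\zeta_i=0$. Use the weights
$$w=k^{-1}\mathbf 1+k^{-2}\zeta$$
if $\|\zeta\|\le k/2$, and uniform weights otherwise. The second case has probability at most $4/k$. In both cases, all weights are at least $1/(2k)$.

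Write $\zeta=\zeta'+tv$ with $\zeta'\perp v$. Given the components, $t$ is standard normal and independent of $\zeta'$. Consider a modified experiment in which the samples are generated using $\zeta'$ in place of $\zeta$. When $\|\zeta\|\le k/2$, (15) shows that this changes the law of one sample by at most $k^{-C}$ in total variation. It therefore changes the law of the estimator's output by at most $1/k$.

In the modified experiment, the output is independent of $t$ given the components and $\zeta'$. Because the components are separated, at most one labelling of that output can be $\varepsilon$-accurate for their means and covariances. Accuracy for the weights then confines $v^{\mathsf T}w=k^{-2}t$ to an interval of length $2\sqrt k\,\varepsilon$, determined independently of $t$. Equivalently, it confines $t$ to an interval of length $2k^{-1/2}$. This has probability $O(k^{-1/2})$.

The success probability in the original experiment is therefore $o(1)$. Since the weights were drawn independently of the perturbation, the same bound holds for some fixed weight vector. ∎
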